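# Uniqueness of large solutions in Lipschitz domains: a proof of McKenna's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a bounded Lipschitz domain the problem $\Delta u=f(u)$, $u=+\infty$ on the boundary, has at most one solution for every continuous nondecreasing $f$. More generally, it has exactly one solution if $f$ satisfies the Keller–Osserman condition and $f(t)+\lambda_1t$ is nondecreasing. This proves a conjecture of McKenna, previously known in this generality only for balls. The proof rests on an explicit barrier for the linearized equation.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a bounded domain, let $f\in C(\mathbb R)$, and let $b$ be positive and Lipschitz on $\overline\Omega$. The main case is $b\equiv1$. A *large solution* is a solution of

$$\Delta u=b(x)f(u)\ \text{ in }\Omega,\qquad u(x)\to+\infty\ \text{ as }x\to\partial\Omega. \tag{1}$$

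Solutions are continuous functions satisfying the equation in distributions, so they are $C^1$. We say that $f$ satisfies the Keller–Osserman condition [8, 13] if, for some $a$,

$$f\ge0\text{ on }[a,\infty),\qquad \int^\infty\frac{dt}{\sqrt{F(t)}}<\infty,\qquad\text{where } F(t)=\int_a^tf. \tag{KO}$$

Let $\lambda_1$ be the first Dirichlet eigenvalue of $-\Delta\varphi=\lambda b\varphi$ in $\Omega$.

**Conjecture** (McKenna; see [2, Conjecture 1.3]). *Let $\Omega$ be smooth and $b\equiv1$. If $f\in C^1(\mathbb R)$ satisfies (KO) and $f(t)+\lambda_1t$ is increasing, then (1) has exactly one solution.*

### Previous results

Costin and Dupaigne [2] proved the conjecture when $\Omega$ is a ball. In other domains, uniqueness has required further hypotheses on $f$. The most general results are the following.

- Marcus and Véron [12] treated convex $f$ when the boundary is locally a continuous graph.
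- Alarcón, Díaz and Rey assumed that $f(t)/t$ is eventually nondecreasing. López-Gómez and Maire assumed that $f$ is superadditive up to a constant. See the account in [9, §1].
- López-Gómez, Maire and Véron [10] treated Lipschitz domains under positivity and growth assumptions on $\ell\mapsto\inf_{s\ge0}(f(s+\ell)-f(s))$.
- Costin and Dupaigne [2] treated smooth domains under a fast-growth condition. For $f(t)=t^p$ it means $p>3$.
- Costin, Dupaigne and Goubet [3] treated $C^3$ mean-convex domains when $\sqrt F$ is eventually convex.
- Kim [9] treated convex domains under the same condition on $F$. He also treated $C^{1,1}$ domains when $fF^{-\alpha/2}$ is eventually nondecreasing for some $\alpha\in(0,1)$ and further growth conditions hold.

The question for general nondecreasing $f$ is stated as open in [3]. In August 2026 it was reported in [9] to be open beyond balls, even for ellipsoids.

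### New results

**Theorem 1.** *Let $\Omega$ be a bounded Lipschitz domain. If $f$ satisfies (KO) and $f(t)+\lambda_1t$ is nondecreasing on $\mathbb R$, then (1) has exactly one solution.*

**Corollary 2.** *In a bounded Lipschitz domain, (1) has at most one solution for every continuous nondecreasing $f$.*

Uniqueness follows from a statement that involves $f$ only near infinity. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Let $\omega_\Omega$ solve $-\Delta\omega_\Omega=1$ in $\Omega$ with $\omega_\Omega=0$ on $\partial\Omega$.

**Theorem 3.** *Let $\Omega$ be a bounded Lipschitz domain. Assume (KO), and assume that $f(t)+Kt$ is nondecreasing for large $t$, for some $K\ge0$. Let $u_1,u_2$ solve $\Delta u=bf(u)$ in $\{0<d<r\}$ and tend to $+\infty$ as $d\to0$. Then $|u_1-u_2|\le C\omega_\Omega$ near $\partial\Omega$. In particular, $u_1-u_2\to0$ at $\partial\Omega$.*

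For example, take a nondecreasing $f$ that equals $4^j$ on $[2^j,\frac32 2^j]$ for every $j\ge1$. It is covered by these results and satisfies none of the hypotheses in the list above.

Some assumption on $\partial\Omega$ is necessary, since uniqueness fails for subcritical powers in a punctured ball [3]. A separate short argument handles Hölder domains, at the price of a logarithmic strengthening of (KO).

**Theorem 4.** *Let $N\ge2$ and $b\equiv1$. Let $\Omega$ be bounded and locally the subgraph of a $C^{0,\alpha}$ function, $0<\alpha\le1$. Suppose $f$ is nondecreasing and $f(t)\ge t(\log t)^p$ for large $t$, with $p>2+2N/\alpha$. Then (1) has at most one solution.*

### Method

Our argument resembles in outline the scheme used by Wang, Pang and Chen [14] for a parabolic blow-up problem, which has antecedents in [1, 5]. They trap all solutions using problems on inner and outer parallel domains. They control these problems by a barrier that is a *sum* of blow-up profiles, with constants independent of the shift of the domain. To make the sum a supersolution they use regular variation of $f$ and lose a multiplicative constant. Removing that constant requires convexity.

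We construct a barrier for the derivative of the solution with respect to the shift, that is, to its Hadamard variation. This derivative solves a linear equation, so barriers can be added freely. A multiplicative constant is now harmless, because we integrate over a vanishing range of shifts.

The new ingredient is the barrier itself (Lemma 5). It is an auxiliary function of Bernstein type with two corrections built from the one-dimensional profile. One acts where $|\nabla u|$ is large compared with $\sqrt{F(u)}$, and the other acts elsewhere. Both corrections are $O(|\nabla u|)$ exactly because the integral in (KO) converges.

## 2. Standard facts

In Sections 2–5, $\Omega$ is Lipschitz and $\mathcal B$ is an open ball containing $\overline\Omega$. We extend $b$ to a bounded Lipschitz function on $\mathbb R^N$ with $b\ge b_0>0$. We use standard linear elliptic theory [6] and the method of sub- and supersolutions.

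**(F1)** If $g\ge0$ is nondecreasing and satisfies (KO), then $g(t)/t\to\infty$. Indeed,
$$\frac{t/2}{\sqrt{tg(t)}}\le\int_{t/2}^t\Big(\int_0^sg\Big)^{-1/2}ds\to0 .$$

**(F2)** (Keller [8], Osserman [13].) Let $g$ be as in (F1) and $\theta>0$. Suppose $v$ is continuous in an open set $D$ and $\Delta v\ge\theta g(v)$ in $\{v>t_0\}$. Then $v(x)\le C$, where $C$ depends only on $N,g,\theta,t_0$ and a lower bound for $\operatorname{dist}(x,\partial D)$.

**(F3)** Let $c$ be continuous, and suppose some positive $M\in C^2(\overline{\mathcal B})$ satisfies $\Delta M+cM<0$. Let $D\subset\mathcal B$ be open and $w\in C(D)$. If $\Delta w+cw\ge0$ in $\{w>0\}$ and $\limsup w\le0$ at $\partial D$, then $w\le0$.

Otherwise $m=\sup w/M>0$ is attained in $D$, and $w-mM$ is strictly subharmonic near a maximum point.

**(F4)** For every $\eta>0$ there is $\chi\in C_c^\infty(\mathcal B)$, with $0\le\chi\le1$ and $\chi=1$ near $\partial\Omega$, such that the solution of
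$$-\Delta P=\chi\ \text{ in }\mathcal B,\qquad P=0\ \text{ on }\partial\mathcal B$$
satisfies $0\le P\le\eta$. This follows from $|\partial\Omega|=0$ and $\|P\|_\infty\le C\|\chi\|_{L^N}$.

## 3. A barrier for the linearized equation

Throughout, $|D^2v|$ is the Frobenius norm.

**Lemma 5.** *Let $g:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing and satisfy (KO). Let $A,\Lambda\ge1$. There are a constant $C_0>0$ and a continuous function $\Gamma$ on $[0,\infty)^2$, depending only on $N,g,A,\Lambda$, such that*
$$r\le\Gamma(t,r)\le2r$$
*and the following holds.*

*Let $v\ge0$ be $C^3$ in an open set, and let $L=\Delta-V(x)$. Assume that*
$$V\ge-\Lambda,\qquad |\Delta v|+|L\nabla v|\le\Lambda\,(g(v)+1),\qquad \Lambda\Delta v\ge g(v)-\Lambda^2, \tag{2}$$
*where $L$ acts on $\nabla v$ componentwise. Put*
$$W=\Gamma(v,|\nabla v|),\qquad \mathcal E=|D^2v|+|\nabla v|+g(v)+1 .$$
*If $\varphi\in C^2$ satisfies $\varphi\ge W$ near $x_0$ and $\varphi(x_0)=W(x_0)$, then*
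$$L\varphi(x_0)\ge A\,\mathcal E(x_0)-C_0. \tag{3}$$

No upper bound on $V$ is assumed.

**Proof.**

*Step 1: construction.* Let $A_1=2\Lambda+A(\Lambda+1)+1$. Choose $\sigma\ge1$ such that
$$s^3\ge6\Lambda s+A_1\quad\text{for all }s\ge\sigma,$$
and put $\beta=N\Lambda^2\sigma^3$. For a parameter $T\ge1$ and for $t\ge-1$, define
$$\gamma(t)=g(t_+)+T,\qquad G(t)=\Big(2\int_{-1}^t\gamma\Big)^{1/2},\qquad \psi(t)=\int_t^\infty\frac{ds}{G(s)},\qquad\delta=\psi(-1).$$
By (KO), $\delta<\infty$. By dominated convergence, $\delta\to0$ as $T\to\infty$. Fix $T$ so large that
$$4\beta\sigma\delta\le1,\qquad 2\delta s\big[2N^2(A+2s)^2+A+\Lambda\big]\le1+s^3\quad\text{for all }s\ge0. \tag{4}$$

The function $G$ is an increasing bijection from $[-1,\infty)$ onto $[0,\infty)$. For $t>-1$,
$$G'=\gamma/G,\qquad\psi'=-1/G,\qquad\psi''=\gamma/G^3 .$$
Monotonicity of $G$ and $\gamma$ gives $(t+1)/G(t)\le\delta$ and $G(t)^2\le2(t+1)\gamma(t)$. Hence
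$$G\le2\delta\gamma. \tag{5}$$

Define a convex function $\Theta\in C^2([0,\infty))$ by
$$\Theta(0)=\Theta'(0)=0,\qquad\Theta''(r)=\frac{\beta}{\gamma(G^{-1}(r/\sigma))}.$$
The substitution $r=\sigma G(t)$ gives
$$0\le\Theta'\le\int_0^\infty\Theta''\,dr=\beta\sigma\int_{-1}^\infty\frac{dt}{G(t)}=\beta\sigma\delta\le\tfrac14 .$$
Set
$$\Gamma(t,r)=r+\Theta(r)+2r\psi(t).$$
Since $0\le\psi\le\delta\le\frac14$, we have
$$r\le\Gamma\le2r,\qquad1\le1+\Theta'+2\psi\le2,\qquad0\le r\Theta'(r)-\Theta(r)\le r. \tag{6}$$
Finally, let $C_0=2\sigma^3(T+\Lambda^2)$.

*Step 2: the case $\nabla v(x_0)=0$.* Here $\varphi\ge|\nabla v|\ge0=\varphi(x_0)$ near $x_0$. Therefore $\nabla\varphi(x_0)=0$ and $L\varphi(x_0)=\Delta\varphi(x_0)\ge0$.

Also $|\nabla v|\le\varphi=O(|x-x_0|^2)$, so $D^2v(x_0)=0$. By (2), $g(v(x_0))\le\Lambda^2$. Since $\sigma^3\ge A$, we get $A\mathcal E(x_0)\le A(\Lambda^2+1)\le C_0$, and (3) holds.

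*Step 3: computation when $\nabla v(x_0)\ne0$.* Now $W$ is $C^2$ near $x_0$ and $L\varphi(x_0)\ge LW(x_0)$. It suffices to estimate $LW(x_0)$.

Write $\rho=|\nabla v|$, and rotate the axes so that $\nabla v(x_0)=\rho e_N$. At $x_0$, put
$$q=v_{NN},\qquad Q=\Big(\sum_{i<N}\sum_{j\le N}v_{ij}^2\Big)^{1/2},\qquad s=\frac{\rho}{G(v)},$$
and write $\gamma$ for $\gamma(v)$. Note that $g(v)+1\le\gamma$.

We have $|\Delta v-q|\le\sqrt{N-1}\,Q$ and $|D^2v|^2\le q^2+2Q^2$. Together with (2) and (5), this gives
$$|q|\le\Lambda\gamma+NQ,\qquad \mathcal E\le(\Lambda+1)\gamma+2NQ+\rho,\qquad\rho\le2\delta s\gamma. \tag{7}$$

Differentiating $\rho^2=|\nabla v|^2$ gives, at $x_0$,
$$\partial_j\rho=v_{Nj},\qquad L\rho=\frac{Q^2}{\rho}+Lv_N\ge\frac{Q^2}\rho-\Lambda\gamma .$$
By the chain rule,
$$L[\Theta(\rho)]=\Theta'L\rho+\Theta''|\nabla\rho|^2+V(\rho\Theta'-\Theta)$$
and
$$\begin{aligned}L[\rho\psi(v)]&=\psi L\rho+2\psi'\rho q+\psi''\rho^3+\psi'\rho\,\Delta v\\&=\psi L\rho+\gamma s^3-s(2q+\Delta v).\end{aligned}$$
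We combine these identities using (2), (6), (7) and $|\nabla\rho|^2\ge q^2$:
$$LW\ge\frac{Q^2}\rho-2\Lambda\gamma-\Lambda\rho+\Theta''q^2+2\gamma s^3-6\Lambda\gamma s-4NsQ .$$
Subtracting $A\mathcal E$ and using (7) again,
$$LW-A\mathcal E\ge\frac{Q^2}\rho-2N(A+2s)Q-(A+\Lambda)\rho+\Theta''q^2+\gamma\,(2s^3-6\Lambda s-A_1+1).$$
Young's inequality gives
$$2N(A+2s)Q\le\frac{Q^2}{2\rho}+2N^2(A+2s)^2\rho .$$
By (4) and the last inequality in (7),
$$\big[2N^2(A+2s)^2+A+\Lambda\big]\rho\le(1+s^3)\gamma .$$
Therefore
$$LW-A\mathcal E\ \ge\ \frac{Q^2}{2\rho}+\Theta''(\rho)\,q^2+\gamma\,(s^3-6\Lambda s-A_1). \tag{8}$$

*Step 4: the two regimes.* If $s\ge\sigma$, the right side of (8) is nonnegative and (3) follows.

Suppose $s<\sigma$. Then $G^{-1}(\rho/\sigma)\le v$, so $\Theta''(\rho)\ge\beta/\gamma$. By (7) and (4),
$$\frac1{2\rho}\ge\frac1{4\delta\sigma\gamma}\ge\frac\beta\gamma .$$
Moreover, $Q^2+q^2\ge(\Delta v)^2/N$ and $s^3-6\Lambda s-A_1\ge-\sigma^3$. Hence (8) yields
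$$LW-A\mathcal E\ge\sigma^3\Big(\frac{(\Lambda\Delta v)^2}{\gamma}-\gamma\Big)\ge2\sigma^3(\Lambda\Delta v-\gamma)\ge-2\sigma^3(\Lambda^2+T)=-C_0 .$$
The second inequality is $y^2/\gamma\ge2y-\gamma$, and the third follows from (2). ∎

## 4. Inner and outer approximations are close

Let $d_\varepsilon$ be the mollification of $d$ with a standard kernel supported in the ball of radius $\varepsilon$. Then $|d_\varepsilon-d|\le\varepsilon$ and $|\nabla d_\varepsilon|\le1$.

**Lemma 6.** *There are $X\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ and $r_0>0$ such that $X\cdot\nabla d_\varepsilon\le-3$ on $\{|d|<r_0\}$ for all small $\varepsilon$.*

**Proof.** Near a boundary point, in suitable coordinates, $d$ is the signed distance of a global subgraph $\{x_N<\phi(x')\}$, where $\phi$ has Lipschitz constant $\ell$. Put $\theta=1/(1+\ell)$.

The subgraph is mapped into itself by translation by $t(-e_N+\theta\xi)$ whenever $t>0$ and $|\xi|\le1$. So its signed distance is nondecreasing in these directions. Since $|\nabla d|=1$ a.e., the choice $\xi=-\nabla d$ gives $e_N\cdot\nabla d\le-\theta$ a.e. near the point. This inequality passes to $d_\varepsilon$ on a smaller ball.

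Cover $\partial\Omega$ by finitely many of these smaller balls, with directions $e^{(j)}$ and constants $\theta_j$. Take smooth $\zeta_j\ge0$ compactly supported in them, with $\sum\zeta_j=1$ near $\partial\Omega$. Then $X=3\sum_j\zeta_je^{(j)}/\theta_j$ has the required property. ∎

For the rest of this section let
$$h(x,t)=b(x)g(t)-c(x)t .$$
Here $g\in C(\mathbb R)$ is nondecreasing, vanishes on $(-\infty,0]$ and satisfies (KO). The function $c\ge0$ is bounded and Lipschitz on $\mathbb R^N$. We assume that there is $M\in C^2(\overline{\mathcal B})$ with
$$M\ge1,\qquad\Delta M+cM\le-2. \tag{9}$$

**Proposition 7.** *Let $E\subset\Omega$ be compact. There are $\varepsilon_E,C_E,k_0>0$ with the following property. For every $\varepsilon\in(0,\varepsilon_E)$ and every $k\ge k_0$, there are open sets $D^\pm$ with*
$$E\subset D^+\subset\{d\ge2\varepsilon\},\qquad\overline\Omega\subset D^-\subset\mathcal B,$$
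*and functions $v^\pm\in C^2(\overline{D^\pm})$ such that*
$$|\Delta v^\pm-h(x,v^\pm)|\le\varepsilon\ \text{ in }D^\pm,\qquad v^\pm=k\ \text{ on }\partial D^\pm,\qquad v^+-v^-\le C_E\,\varepsilon\ \text{ on }E .$$

The essential point is that $C_E$ does not depend on $k$.

**Proof.**

*Step 1: a family of smooth problems.* By (F1), choose $k_0$ so that $h(x,k)\ge1$ for all $x$ and all $k\ge k_0$. Fix $k\ge k_0$ and a small $\varepsilon\le1$.

Mollify $b,c,g$ at a sufficiently fine scale, which may depend on $k$ and $\varepsilon$. Subtract from the mollification of $g$ its value at $0$. This gives smooth functions $\hat b,\hat c,\hat g$, with $\hat g'\ge0$ and $\hat g(0)=0$, such that $\hat h(x,t)=\hat b(x)\hat g(t)-\hat c(x)t$ satisfies
$$|\hat h-h|\le\varepsilon\ \text{ on }\overline{\mathcal B}\times[0,k],\qquad|\hat g-g|\le1\ \text{ on }[0,k],\qquad\Delta M+\hat cM\le-1. \tag{10}$$
The functions $\hat b,\hat c$ obey the same bounds and Lipschitz bounds as $b,c$.

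For $|\tau|\le3\varepsilon$, let $D_\tau=\{d_\varepsilon>\tau\}$. Its boundary lies in $\{|d|\le4\varepsilon\}$ and is smooth by Lemma 6. We have $\hat h(x,0)=0$ and $\hat h(x,k)\ge0$. So $0$ and $k$ are a subsolution and a supersolution of
$$\Delta v_\tau=\hat h(x,v_\tau)\ \text{ in }D_\tau,\qquad v_\tau=k\ \text{ on }\partial D_\tau .$$
This problem therefore has a solution $v_\tau\in C^\infty(\overline{D_\tau})$ with $0\le v_\tau\le k$. It is the only solution, by (F3) and $\partial_t\hat h\ge-\hat c$.

Write $v=v_\tau$ and
$$L=\Delta-V,\qquad V=\partial_t\hat h(x,v)\ge-\hat c .$$
By (10), $LM\le-1$. In particular, the Dirichlet problem for $L$ in $D_\tau$ is uniquely solvable.

*Step 2: the derivative in $\tau$.* Let $Y$ be a smooth compactly supported vector field equal to $\nabla d_\varepsilon/|\nabla d_\varepsilon|^2$ near $\{|d_\varepsilon|\le3\varepsilon\}$. Its flow $\Phi_\tau$ maps $D_0$ onto $D_\tau$.

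Pull the problem back to $D_0$. Since $L$ is invertible, the implicit function theorem shows that $\tau\mapsto v_\tau\circ\Phi_\tau$ is $C^1$ with values in $C^{3,1/2}(\overline{D_0})$. Hence $\dot v=\partial_\tau v_\tau$ belongs to $C^2(\overline{D_\tau})$ and satisfies
$$L\dot v=0\ \text{ in }D_\tau,\qquad\dot v=-Y\cdot\nabla v\ \text{ on }\partial D_\tau .$$
Since $v\le k$, on $\partial D_\tau$ we have $\nabla v=-\mu\nabla d_\varepsilon$ for some function $\mu\ge0$. Therefore
$$\dot v=\mu,\qquad|\nabla v|\le\mu,\qquad X\cdot\nabla v\ge3\mu\qquad\text{on }\partial D_\tau. \tag{11}$$

*Step 3: the barrier.* Differentiating the equation in $x$ gives
$$L\nabla v=\hat g(v)\nabla\hat b-v\nabla\hat c .$$
By (F1), for $t\ge0$ we have $t\le C(g(t)+1)$ and $h(x,t)\ge\frac{b_0}2g(t)-C$. Together with (10), this shows that (2) holds with a constant $\Lambda$ independent of $k,\varepsilon,\tau$.

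Consequently, with $\mathcal E$ as in Lemma 5,
$$L(X\cdot\nabla v)=X\cdot L\nabla v+2\sum_{i,j}\partial_iX^j\,v_{ij}+\Delta X\cdot\nabla v\le A\mathcal E, \tag{12}$$
where $A\ge1$ depends only on $X$ and $\Lambda$. Let $W$ and $C_0$ be given by Lemma 5 for these $A,\Lambda$. We claim that
$$Z:=\dot v-X\cdot\nabla v+W-C_0M\le0\quad\text{in }D_\tau. \tag{13}$$

On $\partial D_\tau$, (11) and $W\le2|\nabla v|$ give $Z\le\mu-3\mu+2\mu=0$. If (13) fails, then $m=\max Z/M>0$ is attained at an interior point $x_0$. The $C^2$ function
$$\varphi=(m+C_0)M+X\cdot\nabla v-\dot v$$
then satisfies $\varphi\ge W$, with equality at $x_0$. By $LM\le-1$, $L\dot v=0$ and (12),
$$L\varphi(x_0)\le A\mathcal E(x_0)-C_0-m .$$
This contradicts (3), and (13) follows.

*Step 4: integration.* Require $8\varepsilon\le\min_Ed$. Then $E\subset D_\tau$ and $\operatorname{dist}(E,\partial D_\tau)\ge\frac12\min_Ed$.

By (2) and (F2), $v$ and $\Delta v$ are bounded on a fixed neighbourhood of $E$, uniformly in $k,\varepsilon,\tau$. The interior gradient estimate then bounds $|\nabla v|$ on $E$. Since $W\ge0$, (13) gives
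$$\partial_\tau v_\tau\le X\cdot\nabla v+C_0M\le C\quad\text{on }E,$$
with $C$ independent of $k,\varepsilon,\tau$. Integrate over $\tau\in[-3\varepsilon,3\varepsilon]$, and take $D^\pm=D_{\pm3\varepsilon}$ and $v^\pm=v_{\pm3\varepsilon}$. ∎

## 5. Proofs of the main results

### Proof of Theorem 3

*Reduction to Section 4.* Choose $a>0$ so that $f\ge0$ and $f(t)+Kt$ is nondecreasing on $[a,\infty)$. Put
$$g(t)=f(t)+Kt\ \text{ for }t\ge a,\qquad g(t)=g(a)\,t_+/a\ \text{ for }t<a .$$
This $g$ satisfies the assumptions of Section 4.

Let $M_0$ be a quadratic polynomial with $\Delta M_0=-2$ and $M_0\ge1$ on $\overline{\mathcal B}$. Let $m=1+\max_{\overline{\mathcal B}}M_0$. By (F4), choose $\chi$ and $P$ with $mK\|b\|_\infty P\le1$. Set
$$c=Kb\chi,\qquad M=M_0+mK\|b\|_\infty P .$$
Then $1\le M\le m$ and (9) holds. Also, $h(x,t)=b(x)f(t)$ for $x$ near $\partial\Omega$ and $t\ge a$.

Let $H\in C(\overline\Omega)$ be harmonic in $\Omega$ with $H=M$ on $\partial\Omega$, and put $\omega=M-H$. Since $M$ is positive and superharmonic, $0\le\omega\le M$. Since also $\Delta\omega=\Delta M$ is bounded,
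$$\Delta\omega+c\omega\le-2,\qquad0\le\omega\le C\omega_\Omega .$$

Multiply $u_i$ by a smooth cutoff that equals $1$ near $\partial\Omega$ and is supported in $\{|d|<r\}$. This gives $U_i\in C^1(\Omega)$ with $U_i=u_i$ near $\partial\Omega$. The function $\Delta U_i-h(x,U_i)$ is continuous in $\Omega$ and vanishes near $\partial\Omega$. So, for some constant $\kappa$,
$$|\Delta U_i-h(x,U_i)|\le\kappa\quad\text{in }\Omega,\qquad i=1,2.$$

*Comparison.* Fix $x_0\in\Omega$. Apply Proposition 7 with $E=\{x_0\}$, a small $\varepsilon$, and $k\ge k_0$ so large that $k\ge U_1$ on $\{d\ge2\varepsilon\}$. Consider
$$w^+=U_1-v^+-(\kappa+\varepsilon)\omega\ \text{ in }D^+,\qquad w^-=v^--U_2-(\kappa+\varepsilon)\omega\ \text{ in }\Omega .$$
Where $w^+>0$ we have $U_1>v^+$, and therefore
$$(\Delta+c)w^+\ge b\,\big(g(U_1)-g(v^+)\big)-(\kappa+\varepsilon)+2(\kappa+\varepsilon)\ge0 .$$
In the same way, $(\Delta+c)w^-\ge0$ where $w^->0$.

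Furthermore, $w^+\le0$ on $\partial D^+$ and $w^-\to-\infty$ at $\partial\Omega$. By (F3), $w^\pm\le0$. Adding the two inequalities at $x_0$ gives
$$U_1(x_0)-U_2(x_0)\le C_E\,\varepsilon+2(\kappa+\varepsilon)\,\omega(x_0).$$
Let $\varepsilon\to0$, and then exchange the indices. We obtain $|U_1-U_2|\le2\kappa\omega\le C\omega_\Omega$ in $\Omega$. ∎

### Proof of Theorem 1

Write $\tilde f(t)=f(t)+\lambda_1t$. This function is nondecreasing and tends to $+\infty$ as $t\to+\infty$.

*Uniqueness.* Let $u_1,u_2$ solve (1), and let $w=u_1-u_2$. By Theorem 3, $w\to0$ at $\partial\Omega$. Test the equation
$$-\Delta w+b\,\big(\tilde f(u_1)-\tilde f(u_2)\big)=\lambda_1bw$$
with the compactly supported function $(w-\eta)_+$, and let $\eta\downarrow0$. By monotone convergence, $w_+\in H_0^1(\Omega)$ and
$$\int_\Omega|\nabla w_+|^2+\int_\Omega b\,\big(\tilde f(u_1)-\tilde f(u_2)\big)w_+=\lambda_1\int_\Omega bw_+^2 .$$
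The second integrand is nonnegative. By the variational characterization of $\lambda_1$, it vanishes identically, and $w_+$ is either zero or a first eigenfunction.

Suppose $w_+$ is a first eigenfunction. Then $u_1>u_2$ and $\tilde f(u_1)=\tilde f(u_2)$ throughout $\Omega$. Since $u_2$ takes every large value, for every large $t$ there is $t'>t$ with $\tilde f(t')=\tilde f(t)$. This is false when $t$ is the largest point of a high level set of $\tilde f$.

Hence $u_1\le u_2$, and by symmetry $u_1=u_2$.

*Existence.* We first construct a bounded subsolution. Let $\varphi_1>0$ be a first eigenfunction. Choose $m\ge1$ with $\lambda_1(m-1)\ge\tilde f(0)$, and put $S=\|b\|_\infty|\tilde f(m)|$. By (F4), choose $\chi$ and $P$ with $SP\le1$. For $R>0$, set
$$\underline u=m-SP-R\varphi_1\le m .$$
Then
$$\Delta\underline u+\lambda_1b\,\underline u\ge S\chi+\lambda_1b\,(m-1).$$
Where $\chi=1$, the right side is at least $b\tilde f(m)\ge b\tilde f(\underline u)$. The rest of $\Omega$ is relatively compact in $\Omega$, so $\underline u\le0$ there if $R$ is large. There the right side is at least $b\tilde f(0)\ge b\tilde f(\underline u)$. Thus $\Delta\underline u\ge bf(\underline u)$ in $\Omega$.

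Every large constant $k$ is a supersolution. The method of sub- and supersolutions gives, successively for large integers $k$, solutions $u_k\in C(\overline\Omega)$ with
$$u_k=k\ \text{ on }\partial\Omega,\qquad\underline u\le u_k\le u_{k+1}\le k+1 .$$
By (F1), $f\ge\tilde f/2$ near $+\infty$. So (F2) bounds the $u_k$ locally uniformly. By interior estimates they converge locally uniformly to a solution. The limit lies above every $u_k$, so it tends to $+\infty$ at $\partial\Omega$. ∎

### Proof of Corollary 2

By Theorem 1, it suffices to recall why the existence of a large solution $u$ forces (KO).

If $f\le0$ everywhere, then $u$ is superharmonic and has an interior minimum. It is then constant, which is impossible. So $f(a)>0$ for some $a$.

Suppose the integral in (KO) diverges. Then for every $m\ge a$ the problem
$$y''=\|b\|_\infty f(y),\qquad y(0)=m,\qquad y'(0)=0$$
has a solution $y\ge m$ on all of $\mathbb R$. For $z\in\Omega$, the function $y(x_1-z_1)$ is a bounded subsolution in $\Omega$. Comparison gives $u(z)\ge m$ for every $m\ge a$, a contradiction. ∎

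## 6. Hölder domains: proof of Theorem 4

We combine local translations, as used by Marcus and Véron [11], with Domar's argument [4] for bounding subharmonic functions. Let $u_1,u_2$ be large solutions.

*Step 1: superlevel sets.* Put $f_0(t)=t(\log t)^p$, and let $t$ be large. The radial solution of $\Delta y=f_0(y)$ with $y(0)=t$ is increasing and satisfies $y'(r)\le rf_0(y)/N$. Hence $y''\ge f_0(y)/N$, and $y$ blows up at a radius
$$R(t)\le\sqrt N\int_t^\infty\Big(2\int_t^sf_0\Big)^{-1/2}ds\le C(\log t)^{1-p/2}.$$
By comparison, $u_1(x)\le t$ whenever $d(x)>R(t)$.

In a Hölder domain, $|\{0<d\le r\}|\le Cr^\alpha$. So for all large $j$,
$$\big|\{u_1-\min_\Omega u_2>4^j\}\big|\le m_j:=Cj^{-\alpha(p/2-1)} .$$
Define $r_j$ by $|B_{r_j}|=8m_j$. The assumption on $p$ gives $\sum r_j<\infty$.

*Step 2: translations.* Take coordinates centred at a boundary point, so that $\Omega\cap B_{4R}=\{x_N<\phi(x')\}\cap B_{4R}$. For $0<\varepsilon<R$, define on $B_{3R}$
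$$w_\varepsilon(x)=\begin{cases}\big(u_1(x)-u_2(x+\varepsilon e_N)\big)_+&\text{if }x_N+\varepsilon<\phi(x'),\\0&\text{otherwise.}\end{cases}$$
Near the graph $x_N+\varepsilon=\phi(x')$, the function $u_1$ is locally bounded while the translate of $u_2$ blows up. So $w_\varepsilon$ vanishes near that graph. Since $f$ is nondecreasing, $w_\varepsilon$ is continuous and subharmonic in $B_{3R}$. By Step 1, $|\{w_\varepsilon>4^j\}|\le m_j$ for large $j$.

*Step 3: a bound independent of $\varepsilon$.* Suppose $w_\varepsilon(x)\ge4^{j+1}$ and $\overline{B_{r_j}(x)}\subset B_{3R}$. Then $w_\varepsilon\ge4^{j+2}$ somewhere in $B_{r_j}(x)$. Otherwise its mean over that ball would be at most $4^j+4^{j+2}/8<4^{j+1}$.

Choose a large $J$ with $\sum_{j\ge J}r_j<R/2$. If $w_\varepsilon\ge4^{J+1}$ at a point of $\overline{B_{2R}}$, iteration makes $w_\varepsilon$ unbounded on $\overline{B_{5R/2}}$, which is impossible. So $w_\varepsilon\le4^{J+1}$ on $\overline{B_{2R}}$.

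*Step 4: conclusion.* Let $H$ be the Perron solution of Laplace's equation in $\Omega\cap B_{2R}$ with boundary data $4^{J+1}(|x|/R-1)_+$. By Step 3, and because $w_\varepsilon=0$ on $\partial\Omega\cap B_{3R}$, we have $w_\varepsilon\le H$. Letting $\varepsilon\to0$ gives $(u_1-u_2)_+\le H$ in $\Omega\cap B_{2R}$.

The function $H$ is bounded. By Kellogg's theorem, the irregular boundary points form a polar set [7]. So $H$ tends to $0$ at every point of $\partial\Omega\cap B_R$ outside a polar set.

Cover $\partial\Omega$ by finitely many such balls $B_R$. Then $(u_1-u_2)_+$ is a bounded subharmonic function in $\Omega$ that tends to $0$ at every boundary point outside a polar set. By the extended maximum principle [7], it vanishes. Exchanging $u_1$ and $u_2$ completes the proof. ∎
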